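# Formulas and circuits for distance-k connectivity at every distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rossman proved that bounded-depth formulas for distance-$k$ connectivity on $n$ vertices need size $n^{\Omega(\log k)}$ when $k\le\log\log n$. We prove this for all $k\le n$ and all depths up to $c\log n/\log\log k$. Enlarging this depth range by an unbounded factor would separate $\mathsf{NC}^1$ from $\mathsf{NL}$. We also prove an $n^{\Omega(k^{1/(2d)})}$ lower bound for circuits of depth $d\le c\log n/\log\log n$ and $k\le n^c$. In particular, the optimal depth of polynomial-size circuits is $\Theta(\log k)$ for all $k\le n^{1/\log\log n}$.

## 1. Introduction

Logarithms are base 2. Formulas and circuits have unbounded fan-in AND and OR gates, with literals or constants as inputs. The size of a formula is its number of leaves, and the size of a circuit is its number of nodes. Throughout, $n$ is sufficiently large.

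$\mathrm{STCONN}(k)$ asks whether an $n$-vertex graph, directed or undirected, has a path of length at most $k$ between two given vertices. Recursive doubling solves it in depth $O(\log k)$, by polynomial-size circuits and by formulas of size $n^{O(\log k)}$.

Our lower bounds hold already for the promise problem $\mathrm{PMM}_{n,k}$. Its input is the matrices of $k$ permutations $\pi_1,\dots,\pi_k$ of $[n]$, and it asks whether $\pi_k\cdots\pi_1(1)=1$.

### Previous results

- Rossman [R1] proved that formulas of depth $\log n/(\log\log n)^{O(1)}$ for $\mathrm{STCONN}(k)$ need size $n^{\Omega(\log k)}$, **provided $k\le\log\log n$**. In that range, polynomial-size circuits therefore need depth $\Omega(\log k)$, improving the $\Omega(\log\log k)$ of Beame, Impagliazzo and Pitassi [BIP]. For fixed $k$, Kush and Rossman [KR] improved the exponent to $0.35\log k-O(1)$.
- Chen, Oliveira, Servedio and Tan [COST] proved that depth-$d$ circuits need size $n^{\Omega(k^{1/d}/d)}$ for $k\le n^{1/5}$. For polynomial size they obtain depth $\Omega(\log k/\log\log k)$, for all $k$.
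- Rossman [R3] proved bounds of $n^{\Omega(dk^{1/(2d)})}$ for formulas and $n^{\Omega(k^{1/(2d)})}$ for circuits of depth $d+1$ that multiply sub-permutation matrices, for $k\le\log^*n$ and $d\le\log k$.
- Lower bounds for parity [H, R2] apply to all $k$, but reach $n^{\Omega(\log k)}$ only at depth $O(\log k/\log\log n)$.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that, for all $4\le k\le n$, every formula of depth at most $c\log n/\log\log k$ computing $\mathrm{STCONN}(k)$ has size at least $n^{c\log k}$.

This follows from an average-case bound. The *advantage* of a formula is the absolute difference between its acceptance probabilities on a uniform yes-instance and a uniform no-instance of $\mathrm{PMM}_{n,k}$.

**Theorem 2.** For every $0<\varepsilon<1/12$ there is $c>0$ such that the following holds for $4\le k\le n^c$. Every formula of depth at most $c\log n/\log\log k$ with advantage $\delta\ge2/k$ has size at least
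$$n^{(1/12-\varepsilon)\log(\delta k)-4}.$$

**Theorem 3.** There is $c>0$ such that, for $2\le k\le n^c$ and $1\le d\le c\log n/\log\log n$, every depth-$d$ circuit for $\mathrm{PMM}_{n,k}$ has size at least $n^{c\,k^{1/(2d)}}$.

**Corollary 4.**

(a) For $4\le C\le k\le n^{1/\log\log n}$, the minimum depth of a circuit of size at most $n^C$ for $\mathrm{STCONN}(k)$ is $\Theta(\log k/\log C)$.

(b) For $4\le d\le\log n$, some function with polynomial-size circuits of depth $d$ needs size $n^{\Omega(d)}$ on formulas of depth $c\log n/\log d$.

Theorem 1 removes the restriction on $k$ from the main theorem of [R1] and enlarges its depth range. Section 7 shows that the new depth range is the largest possible, up to a constant factor, short of proving $\mathsf{NL}\not\subseteq\mathsf{NC}^1$. Corollary 4(a) removes the $\log\log k$ loss in the depth bound of [COST]. Corollary 4(b) was proved in [R1] for $d\le\log\log\log n$.

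We do not improve everything. For very small $k$, our constant $1/12$ is below those of [R1, KR]. For small $d$, the bound of [COST] for $\mathrm{STCONN}(k)$ exceeds that of Theorem 3. For $k=n^{\Omega(1)}$, a bound like Theorem 1 already follows from parity.

### Method

From [R1] we take the idea of planting a random path and showing that a gate is unlikely to notice several separated parts of it. Cases (B) and (C) of Lemma 10 are analogues of the balanced and one-sided inequalities there. Permutation instances were used in [BIP], and projections that merge variables in [COST].

Two new steps remove the restriction on $k$.

1. A symmetry of permutation instances lets one Boolean variable control a whole segment of the path. We then lose a factor per segment instead of per edge.
2. We avoid enumerating the doubly exponentially many join trees. Instead we track ordinary sensitivity along the path and make one cut at each scale.

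Apart from the parity lower bound [H], we use one external result. A $p$-random restriction independently leaves each variable free with probability $p$ and otherwise sets it to a uniform bit. Write $\mathrm{DT}$ for decision-tree depth.

**Criticality theorem** (Harsha, Molli and Shankar [HMS, Theorem 1.1]). There is an absolute constant $C_0\ge1$ such that the following holds. If $h$ has a formula of depth at most $d$ and size at most $S$, and $\rho$ is a $p$-random restriction, then for all integers $t\ge1$,
$$\Pr[\mathrm{DT}(h|_\rho)\ge t]\le(p\lambda)^t,\qquad\text{where }\lambda=\Big(C_0\Big(1+\frac{\log S}{d}\Big)\Big)^d .$$

Note that $\lambda$ is increasing in $d$ and in $S$.

## 2. Planting a path

Let $2\le k\le n-2$ and $N=\lfloor n/(k+1)\rfloor$. Fix disjoint sets $X_0,\dots,X_k\subseteq[n]$ of size $N$. Choose independently and uniformly
$$x\in X_0\times\dots\times X_k,\qquad\sigma=(\sigma_0,\dots,\sigma_k)\in\mathrm{Sym}(n)^{k+1}.$$
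For $\tau\in\mathrm{Sym}(n)^k$, let $\sigma[\tau]$ be the input with $\pi_j=\sigma_j\tau_j\sigma_{j-1}^{-1}$.

For $W\subseteq[k]$, let $\tau^{x,W}_j$ be the transposition $(x_{j-1}\ x_j)$ if $j\in W$, and the identity otherwise. For a Boolean function $f$ of the input, write
$$f(x,W)=f(\sigma[\tau^{x,W}]),$$
leaving $\sigma$ implicit. One can picture $n$ parallel tracks, with $j\in W$ switching tracks $x_{j-1}$ and $x_j$ at layer $j$.

**Lemma 5.** Let $\mathcal E$ be the event $\sigma_0(x_0)=\sigma_k(x_k)=1$, which has probability $n^{-2}$. Given $\mathcal E$, the input $\sigma[\tau^{x,W}]$ is a uniform yes-instance if $W=[k]$, and a uniform no-instance if $W=[k]\setminus\{j\}$.

*Proof.* The product $\tau_k\cdots\tau_1$ sends $x_0$ to $x_k$ in the first case and to $x_{j-1}\ne x_k$ in the second. So the answers are as stated.

Let $G$ be the group of tuples $(g_0,\dots,g_k)$ of permutations with $g_0(1)=g_k(1)=1$. The conditional law of the input is invariant under the action $\pi_j\mapsto g_j\pi_jg_{j-1}^{-1}$ of $G$. This action has exactly two orbits, the yes-instances and the no-instances. Indeed, $g_1,\dots,g_{k-1}$ can make $k-1$ of the permutations trivial, and the stabilizer of $1$ has two double cosets in $\mathrm{Sym}(n)$. ∎

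The *components* of $W$ are its maximal intervals. Put $V(W)=\bigcup_{j\in W}\{j-1,j\}$. Then $f(x,W)$ depends only on the coordinates of $x$ in $V(W)$. Call $A,A'\subseteq[k]$ *separated* if $V(A)\cap V(A')=\emptyset$. Distinct components of a set are separated.

Write $W-j$ for $W\setminus\{j\}$, and define
$$\mathrm{Sens}(f,x,W)=\{j\in W: f(x,W)\ne f(x,W-j)\}.$$
A component $K$ of $W$ is *live for $(f,W)$* at $x$ if
$$f(x,Z)\ne f(x,Z\setminus K)\quad\text{for some }Z\in\{W\}\cup\{W-j:j\in W\}.$$
Both notions depend only on the coordinates of $x$ in $V(W)$.

**Lemma 6.** Fix $f$ and $x$, and omit them from the notation.

(a) A component of $W$ that meets $\mathrm{Sens}(W)$ is live.

(b) If the component $K$ is not live, then $\mathrm{Sens}(W\setminus K)=\mathrm{Sens}(W)$.

(c) If $j\in\mathrm{Sens}(W)$ and $z\notin\mathrm{Sens}(W)\cup\mathrm{Sens}(W-j)$, then $j\in\mathrm{Sens}(W-z)$.

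*Proof.* (a) If $j\in K\cap\mathrm{Sens}(W)$, then one of $f(W)$ and $f(W-j)$ differs from $f(W\setminus K)$.

(b) By (a), $K$ misses $\mathrm{Sens}(W)$. Deleting $K$ changes neither $f(W)$ nor any $f(W-j)$.

(c) We have $z\ne j$ and $f(W-z)=f(W)\ne f(W-j)=f(W-j-z)$. ∎

## 3. Separated segments are rarely live

Fix $d$ and $S$, let $\lambda$ be as in the criticality theorem, and put
$$\Lambda=\lceil10k\log n\rceil,\qquad\alpha=\frac{6\Lambda\lambda}{N},\qquad\beta=2(k+1)\alpha=O\Big(\frac{k^3\lambda\log n}{n}\Big).$$
For pairwise separated sets $A_0,A_1,\dots,A_r$, define
$$\partial f(x;A_0;A_1,\dots,A_r)=\bigoplus_{T\subseteq[r]}f\Big(x,\ A_0\cup\bigcup_{a\in T}A_a\Big).$$
Call $\sigma$ *regular for $f$* if, for all $r\ge1$, all such sets, and every fixing of the coordinates of $x$ in $V(A_0)$,
$$\Pr_x[\partial f(x;A_0;A_1,\dots,A_r)=1]\le\alpha^r.\tag{1}$$

**Lemma 7.** If $f$ has a formula of depth at most $d$ and size at most $S$, then $\sigma$ is regular for $f$ except with probability at most $n^{-6k}$.

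*Proof.* Fix the sets and the coordinates in $V(A_0)$. We may assume that $A_1,\dots,A_r$ are nonempty, since otherwise $\partial f=0$. Thus $r\le k$. Let $q(\sigma)$ be the left side of (1).

*One variable per copy of a segment.* List each $X_j$ in an independent uniformly random order $x_j^1,\dots,x_j^N$. Introduce Boolean variables $y_{a,i}$ for $a\in[r]$ and $i\in[N]$. Define $\tau(y)$ as follows.

- If $j\in A_a$ with $a\ge1$, then $\tau_j(y)$ is the product of the disjoint transpositions $(x^i_{j-1}\ x^i_j)$ over those $i$ with $y_{a,i}=1$.
- If $j\in A_0$, then $\tau_j(y)$ is the fixed transposition $(x_{j-1}\ x_j)$.
- Otherwise $\tau_j(y)$ is the identity.

Let $h(y)=f(\sigma[\tau(y)])$. Every matrix entry of $\sigma[\tau(y)]$ is a constant or a literal in $y$. Hence $h$ has a formula of depth at most $d$ and size at most $S$.

*Absorbing the ones of a restriction.* Let $\rho$ be a $p$-random restriction with $p=1/(2\lambda)$. Let $\rho^0$ have the same free variables and set all others to $0$. We claim that, for fixed orderings and fixed $\rho$, the functions $h|_\rho$ and $h|_{\rho^0}$ have the same distribution over $\sigma$.

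Let $\tau^0(y)$ denote $\tau(y)$ under $\rho^0$. Under $\rho$ we have $\tau_j(y)=\phi_j\tau_j^0(y)$, where $\phi_j$ is the product of the transpositions in layer $j$ whose variables are set to $1$.

The variable $y_{a,i}$ moves only the points $x^i_j$ with $j\in V(A_a)$. By separation, these sets of points are pairwise disjoint and avoid the points moved by $A_0$. Hence every $\phi_j$ commutes with every $\tau^0_{j'}(y)$.

Put $\psi_j=\phi_j\cdots\phi_1$ and $\psi_0=\mathrm{id}$. Then $\tau_j(y)=\psi_j\tau^0_j(y)\psi_{j-1}^{-1}$. So $\sigma[\tau(y)]=\sigma'[\tau^0(y)]$, where $\sigma'_j=\sigma_j\psi_j$. Since $\sigma'$ is uniform, the claim follows.

Let $e(\sigma)=\Pr[\mathrm{DT}(h|_{\rho^0})\ge\Lambda\mid\sigma]$. The claim and the criticality theorem give $\mathbb E\,e(\sigma)\le2^{-\Lambda}\le n^{-10k}$. By Markov's inequality, $e(\sigma)\le n^{-k}$ except with probability $n^{-9k}$.

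*Counting monomials.* Let $\nu$ be the number of monomials of the form $y_{1,i_1}\cdots y_{r,i_r}$ in the multilinear $\mathbb F_2$-polynomial of $h|_{\rho^0}$.

The coefficient of such a monomial in $h$ is $\partial f(x;A_0;A_1,\dots,A_r)$, where $x_j=x_j^{i_a}$ for $j\in V(A_a)$. These coordinates are independent and uniform. The monomial survives $\rho^0$ with probability $p^r$. Therefore
$$\mathbb E[\nu\mid\sigma]=(pN)^rq(\sigma).$$

A function of decision-tree depth at most $\Lambda$ has at most $2^r\binom\Lambda r\le(2\Lambda)^r$ monomials of degree $r$. This follows by induction from the expansion $g=g_0+y(g_0+g_1)$ at the root. Also $\nu\le N^r$ always. So whenever $e(\sigma)\le n^{-k}$,
$$(pN)^rq(\sigma)\le(2\Lambda)^r+N^rn^{-k}\le(3\Lambda)^r,$$
which is (1).

Finally, there are at most $(k+2)^kn^{k+1}\le n^{3k}$ choices of sets and fixed coordinates. A union bound completes the proof. ∎

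**Lemma 8.** Let $\sigma$ be regular for $f$, and let $K_1,\dots,K_r$ be distinct components of $W$. For every fixing of $x$ outside $V(K_1\cup\dots\cup K_r)$,
$$\Pr_x[K_1,\dots,K_r\text{ are all live for }(f,W)]\le\beta^r.$$

*Proof.* Use induction on $r$, the case $r=0$ being trivial. Suppose $K_1$ is live, as witnessed by $Z$. There are at most $k+1$ choices of $Z$. Put $A_a=Z\cap K_a$ and $A_0=Z\setminus(K_1\cup\dots\cup K_r)$.

The function $T\mapsto f(x,A_0\cup\bigcup_{a\in T}A_a)$ of $r$ bits depends on its first bit. So its $\mathbb F_2$-polynomial has a monomial containing that bit. That is,
$$\partial f(x;A_0;(A_a)_{a\in T})=1\quad\text{for some }T\ni1.$$

For fixed $Z$ and $T$, this event has probability at most $\alpha^{|T|}$. It is determined by the fixed coordinates and those in $\bigcup_{a\in T}V(K_a)$. Given these, the other $r-|T|$ components are all live with probability at most $\beta^{r-|T|}$, by induction. The total is at most
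$$(k+1)\alpha(\alpha+\beta)^{r-1}=\frac{\beta^r}{2}\Big(1+\frac1{2(k+1)}\Big)^{r-1}\le\beta^r,$$
since $r\le k$. ∎

## 4. The induction for formulas

Let $F$ have depth at most $d$ and size at most $S$. Replace each gate by a balanced binary tree of gates of the same type. The resulting tree has fewer than $2S$ nodes, and each branch has at most $H=d\lceil\log S\rceil+1$ nodes.

We identify a node with the function it computes. That function still has a formula of depth at most $d$ and size at most $S$. In this section, fix a $\sigma$ that is regular for every node.

Write $w\le u$ if $w$ lies in the subtree of $u$, including $u$ itself. Let $s(u)$ be the number of leaves of that subtree. Since $F$ is a formula,
$$\sum_{w\le u}s(w)\le H\,s(u).\tag{2}$$
If $u$ has children $u_1,u_2$, then
$$\mathrm{Sens}(u,x,W)\subseteq\mathrm{Sens}(u_1,x,W)\cup\mathrm{Sens}(u_2,x,W).\tag{3}$$

Let $J$ be a component of $W$, and let $\mathcal K$ be a set of other components of $W$. Define $E_i(u;W,J,\mathcal K)$ to be the event that
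$$|\mathrm{Sens}(u,x,W)\cap J|\ge64^i\quad\text{and every }K\in\mathcal K\text{ is live for }(u,W).$$
Put $\eta=k^5H\sqrt\beta$ and $\theta=7\eta$, and assume $\eta\le1$.

**Proposition 9.** Let $t=|\mathcal K|$ and suppose $i+t\le\log k$. For every fixing of $x$ outside $V(J\cup\bigcup\mathcal K)$,
$$\Pr_x[E_i(u;W,J,\mathcal K)]\le s(u)\,\theta^i\beta^{t+1}.$$

We prove this by induction on $i$. Abbreviate the event to $E$. By Lemmas 6(a) and 8,
$$\Pr[E]\le\beta^{t+1}.\tag{4}$$
This settles $i=0$. Now let $i\ge1$ and $m=64^{i-1}$.

### 4.1 Three cases

Call $U\subseteq W$ *admissible* if it is the union of

- all components of $W$ outside $\{J\}\cup\mathcal K$,
- the members of a subfamily $\mathcal K(U)\subseteq\mathcal K$, and
- a subset of $J$ with at most two components, called the *pieces* of $U$.

There are at most $2^tk^4\le k^5$ admissible sets.

For a given $x$, write $\mathrm{sens}(w,U)=|\mathrm{Sens}(w,x,U)\cap J|$. Call $(w,U)$ *pruned* if $U$ is admissible and its pieces and all members of $\mathcal K(U)$ are live for $(w,U)$. Any pair with $U$ admissible can be pruned by deleting, one at a time, pieces and members of $\mathcal K(U)$ that are not live. By Lemma 6(b), this does not change $\mathrm{Sens}$.

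**Lemma 10.** For every $x\in E$, one of the following holds. All nodes mentioned lie in the subtree of $u$.

**(A)** Some pruned $(w,U)$ has two pieces and $\mathrm{sens}(w,U)\ge2m$.

**(B)** Some pruned $(w,U)$ and $(w',U')$ have one piece each, these two pieces are separated, and $\mathrm{sens}(w,U),\mathrm{sens}(w',U')\ge m$.

**(C)** Some pruned $(w,U)$ has a single piece $I$ and $\mathrm{sens}(w,U)\ge m$, and some pruned $(v,U')$ has a piece $I'$ separated from $I$. Moreover, $w$ lies in the subtree of the parent of $v$.

*Proof.* Suppose (A) fails. Then pruning any admissible pair with $\mathrm{sens}\ge2m$ leaves exactly one piece.

Let $M(w)$ be the maximum of $\mathrm{sens}(w,U)$ over admissible $U$. Call $w$ *large* if $M(w)\ge4m$, and *small* otherwise. Leaves are small, because a literal reads only one layer. The node $u$ is large.

Call a large node *critical* if both its children are small. The subtree of every large node contains a critical node. By (3), a critical node $w$ has $M(w)<8m$.

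*Choosing nodes.* Let $P=\mathrm{Sens}(u,x,W)\cap J$, so $|P|\ge64m$. Let $e$ be either $\min P$ or $\max P$. Using (3), walk down from $u$ through nodes $v$ with $e\in\mathrm{Sens}(v,x,W)$, and stop at the first small node $v_e$. Its parent is large, so we can choose a critical node $w_e$ in the parent's subtree. Choose a pruned pair $(w_e,U_e)$ with $\mathrm{sens}(w_e,U_e)\ge4m$. It has one piece.

*Choosing a cut.* We seek $z\in P$ such that, for both values of $e$,
$$e\in\mathrm{Sens}(v_e,x,W-z)\qquad\text{and}\qquad\mathrm{sens}(w_e,U_e-z)\ge2m.\tag{5}$$

By Lemma 6(c), the first condition holds unless $z$ lies in $\mathrm{Sens}(v_e,x,W)\cup\mathrm{Sens}(v_e,x,W-e)$. Both $W$ and $W-e$ are admissible and $v_e$ is small. So this excludes fewer than $8m$ points of $J$.

For the second condition, fix a set $P_e$ of $4m$ elements of $\mathrm{Sens}(w_e,x,U_e)\cap J$. For $j\in P_e$, the set $U_e-j$ is admissible, so $\mathrm{sens}(w_e,U_e-j)<8m$. Hence fewer than $16m$ points $z\in J$ lie in $\mathrm{Sens}(w_e,x,U_e-j)$ for more than $2m$ values $j\in P_e$. Exclude these, and also the fewer than $8m$ points of $\mathrm{Sens}(w_e,x,U_e)\cap J$. By Lemma 6(c), every other $z\in J$ satisfies the second condition.

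In total we have excluded fewer than $2(8+16+8)m=64m$ points. So some $z\in P$ satisfies (5). The first condition forces $z\ne e$, so $\min P<z<\max P$.

*Conclusion.* The point $z$ splits $J$ into two separated intervals. Let $J_e$ be the one containing $e$. Pruning $(w_e,U_e-z)$ leaves a single piece $I_e$, with $\mathrm{sens}\ge2m$. This piece lies on one side of $z$.

If $I_e\subseteq J_e$ for both values of $e$, then (B) holds. Otherwise, for some $e$, the piece $I_e$ is separated from $J_e$. Prune $(v_e,W-z)$. The piece $J_e$ survives, because it contains the sensitive point $e$. So (C) holds. ∎

### 4.2 Probabilities of the three cases

In each case we fix the nodes and sets involved, expose coordinates in stages, and take a union bound. Recall that an event concerning $(w,U)$ is determined by the coordinates in $V(U)$. Recall also that $E$ requires every member of $\mathcal K$ to be live for $(u,W)$.

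**Case (A).** One piece $I$ contains at least $m$ sensitive points. Let $I'$ be the other piece, and put $t_1=|\mathcal K(U)|$. Then $E_{i-1}(w;U,I,\mathcal K(U)\cup\{I'\})$ holds. By induction, this has probability at most $s(w)\theta^{i-1}\beta^{t_1+2}$.

Now condition on all coordinates except those of the members of $\mathcal K\setminus\mathcal K(U)$. This determines the preceding event. By Lemma 8, those members are all live for $(u,W)$ with probability at most $\beta^{t-t_1}$. Summing over $w$, $U$ and $I$, and using (2), gives
$$\Pr[E\wedge(\mathrm A)]\le2k^5H\,s(u)\theta^{i-1}\beta^{t+2}\le2\eta\cdot s(u)\theta^{i-1}\beta^{t+1}.$$

**Common setup for (B) and (C).** Let $I$ and $I'$ be the separated pieces of $U$ and $U'$. Partition $\mathcal K$ into
$$\mathcal K_1=\mathcal K(U),\qquad\mathcal K_2=\mathcal K(U')\setminus\mathcal K_1,\qquad\mathcal K_3=\mathcal K\setminus(\mathcal K_1\cup\mathcal K_2),$$
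of sizes $t_1,t_2,t_3$. Expose the unfixed coordinates in three stages:

1. all those outside $V(I'\cup\bigcup\mathcal K_2\cup\bigcup\mathcal K_3)$;
2. those in $V(I'\cup\bigcup\mathcal K_2)$;
3. those in $V(\bigcup\mathcal K_3)$.

Stage 1 determines $E_{i-1}(w;U,I,\mathcal K_1)$, which has probability at most $s(w)\theta^{i-1}\beta^{t_1+1}$. Stages 1 and 2 determine every event concerning $U'$. In stage 3, the members of $\mathcal K_3$ are all live for $(u,W)$ with conditional probability at most $\beta^{t_3}$.

**Case (C).** In stage 2, the piece $I'$ and all members of $\mathcal K_2$ must be live for $(v,U')$. By Lemma 8, this has conditional probability at most $\beta^{t_2+1}$.

Given $w$, there are at most $2H$ choices of $v$, since the parent of $v$ lies on the branch from $u$ to $w$. There are at most $2k^{10}$ choices of $(U,U',I')$. Thus
$$\Pr[E\wedge(\mathrm C)]\le4k^{10}H^2s(u)\theta^{i-1}\beta^{t+2}\le4\eta\cdot s(u)\theta^{i-1}\beta^{t+1}.$$

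**Case (B).** In stage 2, the event $E_{i-1}(w';U',I',\mathcal K_2)$ must hold. By induction, its conditional probability is at most $s(w')\theta^{i-1}\beta^{t_2+1}$. Summing over $w,w',U,U'$ gives
$$\Pr[E\wedge(\mathrm B)]\le\big(k^5H\,s(u)\theta^{i-1}\big)^2\beta^{t+2}.$$
By (4), the same probability is at most $\beta^{t+1}$. The geometric mean of these two bounds gives
$$\Pr[E\wedge(\mathrm B)]\le\eta\cdot s(u)\theta^{i-1}\beta^{t+1}.$$

The three bounds sum to $7\eta\cdot s(u)\theta^{i-1}\beta^{t+1}$. This proves Proposition 9. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** Let $\gamma=\varepsilon/2$. Let $F$ have size $S$, depth at most $d\le c\log n/\log\log k$, and advantage $\delta$. We may assume $S\le n^{\log k}$.

Since $\lambda$ is increasing in $d$ and $S$, and $\log\log k\ge1$,
$$\log\lambda\le\frac{c\log n}{\log\log k}\,\log\Big(C_0\Big(1+\frac{(\log k)^2}{c}\Big)\Big)\le c\Big(\log C_0+3+\log\frac1c\Big)\log n.$$
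Choose $c\le\gamma$ small enough that $\lambda\le n^\gamma$. We have $H=O(\log^3n)$, so
$$\theta=O\big(k^{6.5}\lambda^{1/2}(\log n)^{3.5}\,n^{-1/2}\big)\le n^{-1/2+8\gamma}.$$
In particular $\eta,\beta\le1$. By Lemma 7, $\sigma$ is regular for every node except with probability $2Sn^{-6k}\le n^{-4}$.

Let $Y=|\mathrm{Sens}(F,x,[k])|$. By Lemma 5, given $\mathcal E$, each $j\in[k]$ is sensitive with probability at least $\delta$. Hence $\mathbb E[Y\mid\mathcal E]\ge\delta k$. Since $Y\le k$,
$$\Pr[Y\ge\delta k/2]\ge\frac{\delta}{2n^2}\ge n^{-3}.$$

Apply Proposition 9 at the root, with $W=J=[k]$, $\mathcal K=\emptyset$ and $i=\lfloor\frac16\log(\delta k/2)\rfloor$. This gives $n^{-3}\le n^{-4}+S\theta^i$. As $i\ge\frac16\log(\delta k)-\frac76$,
$$S\ge\tfrac12n^{-3+(1/2-8\gamma)i}\ge n^{(1/12-\varepsilon)\log(\delta k)-4}.\qquad∎$$

**Proof of Theorem 1.** Let $c_1\le1$ be the constant of Theorem 2 for $\varepsilon=1/24$. Put $n'=\lfloor\sqrt n\rfloor$ and $k'=\min\{k,\lfloor n^{c_1/3}\rfloor\}$.

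An instance of $\mathrm{PMM}_{n',k'}$ is a graph with $k'+1$ layers of $n'$ vertices, with perfect matchings between consecutive layers. The first vertices of the two outer layers are connected exactly when the answer is yes, and then their distance is $k'$. So fixing variables turns a formula for $\mathrm{STCONN}(k)$ into one for $\mathrm{PMM}_{n',k'}$ with advantage $1$.

We have $\log n'=\Omega(\log n)$, $\log k'=\Omega(\log k)$ and $k'\le k$. Theorem 2 therefore gives the result once $k$ exceeds an absolute constant. For smaller $k$, note that $\mathrm{STCONN}(k)$ depends on at least $n-2$ variables, and decrease $c$. ∎

## 6. Circuits: proof of Theorem 3

We show that sensitivity along the path is unlikely to grow by a large factor at any single gate. The proof uses random sub-disjunctions of a gate, in the spirit of the randomized conversion in [R3] and of isolation [VV].

### 6.1 Parameters

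Let $\kappa=k^{1/(2d)}$, and suppose that a depth-$d$ circuit of size $s<n^{c\kappa}$ solves $\mathrm{PMM}_{n,k}$. Here $c$ is a sufficiently small absolute constant.

The circuit reads entries from all but at most one column of $\pi_1$. Otherwise, exchanging two unread columns would turn some yes-instance into a no-instance. So $s\ge n-1$, and hence $\kappa\ge1/(2c)$.

Restricting each $\pi_j$ to $\{\mathrm{id},(1\ 2)\}$ gives parity on $k$ bits. So $s\ge2^{\Omega(k^{1/d})}=2^{\Omega(\kappa^2)}$ by [H]. This is a contradiction if $\kappa\ge\frac13\log n$, so assume $\kappa<\frac13\log n$.

Put $r=\lfloor\kappa/6\rfloor$ and $\xi=2^{-2r-3}$. Then
$$r\ge20,\qquad(36r^2)^d\le k,\qquad s\le n^{r/10},\qquad\xi\ge n^{-1/8}.$$

Every gate has a formula of depth at most $d$ and size at most $S=s^d$. So does the OR of any set of children of a gate, or of their negations. With this $S$ we have $\lambda\le(\log n)^{3d}\le n^{3c}$, and $\alpha\le\beta\le n^{-1+7c}$.

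For given $\sigma$ and $x$, now let $M(g)=\max_{W\subseteq[k]}|\mathrm{Sens}(g,x,W)|$. Say that a gate $u$ *jumps* if $M(u)\ge36r^2m$, where $m$ is the maximum of $1$ and the values of $M$ at its children.

Inputs have $M\le1$. On $\mathcal E$, the output has $M=k\ge(36r^2)^d$ by Lemma 5. So some gate jumps with probability at least $n^{-2}$. We will prove that each gate $u$ satisfies
$$\Pr_{\sigma,x}[u\text{ jumps}]\le2s\,n^{-3r/8}.\tag{6}$$
This gives a contradiction, since $2s^2n^{-3r/8}\le2n^{-7r/40}<n^{-2}$.

By duality, assume that $u$ is an OR gate. If it jumps, choose $W$ with $|\mathrm{Sens}(u,x,W)|\ge36r^2m$. By Lemma 6(b), we may assume that all components of $W$ are live. Every child is $0$ at $W$, since the sensitive set of a child equal to $1$ would contain that of $u$.

At most $k^{2t}$ sets have $t$ components. By Lemmas 7 and 8, the probability that some set with at least $r$ components has all of them live for $u$ is at most
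$$n^{-6k}+\sum_{t\ge r}(k^2\beta)^t\le n^{-r/2}.\tag{7}$$
Let $\mathcal J$ be the event that $u$ jumps and $W$ can be chosen with fewer than $r$ components. It remains to bound $\Pr[\mathcal J]$.

### 6.2 Witnesses are rare

Let $\omega=\lceil\log s\rceil+1$. Make the following random choices, independently of each other and of $(\sigma,x)$.

- For $a\in[r]$ and $b\in[\omega]$, let $R_{a,b}$ contain each child of $u$ independently with probability $2^{-b}$. Let $f_{a,b}$ be the OR of $R_{a,b}$.
- For each $m\le k/4$, fix a partition of $[k]$ into consecutive *blocks* $B_1,\dots,B_L$ with lengths in $[4m,8m)$. For each $a\in[r]$ and $i\in[L]$, choose a uniform *cut* $z^a_i\in B_i$.

Given $m$, $W$ and $I\subseteq[L]$, let $I^+$ consist of $I$ and the indices adjacent to it. Put $Q(I)=W\cap\bigcup_{i\in I}B_i$.

Deleting the cuts $z^a_i$ with $i\notin I$ splits $[k]$ into intervals. Let $Q^a(I)$ be the part of $W$ lying in those intervals that contain a block indexed by $I$. Then
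$$Q(I)\subseteq Q^a(I)\subseteq Q(I^+),$$
and $Q^a(I)$ depends only on the cuts with $i\in I^+\setminus I$.

A *witness* consists of a value $m$, a set $W$ with fewer than $r$ components, and at most $r$ steps. Step $a$ specifies an index $b_a\in[\omega]$ and a nonempty list $\mathcal A_a$ of intervals contained in $W$. Define $I_1=\emptyset$, and let $I_{a+1}$ be $I_a^+$ together with the indices of the blocks that meet a member of $\mathcal A_a$. We require:

- the total number $T$ of intervals is at least $r$;
- for each $a$, the set $Q^a(I_a)$ and the members of $\mathcal A_a$ are pairwise separated;
- for each $a$, $\ \partial f_{a,b_a}(x;Q^a(I_a);\mathcal A_a)=1$.

By Lemma 7, $\sigma$ is regular for all $f_{a,b}$ except with probability $r\omega n^{-6k}\le n^{-r}$. Fix such a $\sigma$, the auxiliary choices, and the data of a prospective witness.

All sets used before step $a$ lie in $Q(I_a)\subseteq Q^a(I_a)$. So by (1), the equation of step $a$ holds with probability at most $\alpha^{|\mathcal A_a|}$, conditionally on the earlier equations. All the equations thus hold with probability at most $\alpha^T$.

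There are at most $k^{2r+1}$ choices of $(m,W)$, and at most $(2k^2\omega)^T$ choices of steps with $T$ intervals in total. Therefore
$$\Pr[\text{a witness exists}]\le n^{-r}+k^{2r+1}\sum_{T\ge r}(2k^2\omega\alpha)^T\le n^{-r/2}.\tag{8}$$

### 6.3 A jump often produces a witness

Fix $(\sigma,x)\in\mathcal J$, with its $m$ and $W$. We show that a witness exists with probability at least $\xi^r/s$ over the auxiliary choices.

Let $\mathrm{Pop}(I)$ be the set of children $g$ such that $g(x,Z)=1$ for some $Z$ with $Q(I)\subseteq Z\subseteq W$. This set shrinks as $I$ grows.

We build the witness step by step, using only intervals that meet at most two blocks. Suppose that we are at step $a$, with $I=I_a$, and that fewer than $r$ intervals have been chosen.

Then $I$ is a union of fewer than $r$ runs of consecutive indices, so $|I^+\setminus I|\le2r$. The same bound held at each earlier step, so $|I^+|\le2r^2+2r\le4r^2$. Thus $|Q(I^+)|\le32r^2m$, and some $j\in\mathrm{Sens}(u,x,W)$ lies outside $Q(I^+)$. Some child is $1$ at $W-j$. Hence $\mathrm{Pop}(I^+)\ne\emptyset$.

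*Isolating a child.* Set $b_a=\lceil\log|\mathrm{Pop}(I)|\rceil+1$. For each $g\in\mathrm{Pop}(I^+)$,
$$\Pr[R_{a,b_a}\cap\mathrm{Pop}(I)=\{g\}]\ge\frac1{8|\mathrm{Pop}(I)|}.$$
These events are disjoint. Suppose one of them occurs. Then $f_{a,b_a}$ agrees with $g$ on every set between $Q(I)$ and $W$. Choose $Z$ with $Q(I^+)\subseteq Z\subseteq W$ and $g(x,Z)=1$, and recall that $g(x,W)=0$.

*Cutting.* For each $i\notin I$ in turn, we remove one point of $B_i$ from both $Z$ and $W$ without changing either value of $g$. Removing a point absent from a set does nothing to that set. At each turn at most $2m$ points are forbidden, because $M(g)\le m$.

Treat the indices in $I^+\setminus I$ first, using the random cuts $z^a_i$. Each is allowed with conditional probability at least $1/2$, so all are allowed with probability at least $2^{-2r}$. For the other indices, choose any allowed point.

We obtain sets $Z'$ and $W'$ on which $g$ differs. Each consists of $A_0=Q^a(I)$ together with further components that are separated from $A_0$. Each further component meets at most two blocks, since every block outside $I$ has been cut.

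On one of $Z'$ and $W'$, the value of $g$ differs from $g(x,A_0)$. Let $\mathcal A_a$ be a minimal collection of that set's further components such that
$$g\big(x,A_0\cup\textstyle\bigcup\mathcal A_a\big)\ne g(x,A_0).$$
It is nonempty, and minimality gives $\partial g(x;A_0;\mathcal A_a)=1$. The same equation holds for $f_{a,b_a}$.

*The success probabilities telescope.* We have shown that step $a$ succeeds with conditional probability at least
$$\xi\,\frac{|\mathrm{Pop}(I^+)|}{|\mathrm{Pop}(I)|}.$$
Different steps use independent randomness. Also $I_{a+1}\supseteq I^+$, so $|\mathrm{Pop}(I_{a+1})|\le|\mathrm{Pop}(I^+)|$. By induction on $\ell\ge1$, if at most $\ell$ more intervals are needed in state $I$, then the construction finishes with probability at least $\xi^\ell/|\mathrm{Pop}(I)|$. From the initial state, this is at least $\xi^r/s$.

Comparing with (8) gives
$$\Pr[\mathcal J]\le s\,\xi^{-r}n^{-r/2}\le s\,n^{-3r/8}.$$
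Together with (7), this proves (6) and Theorem 3. ∎

## 7. Consequences and the limit of the depth range

**Proof of Corollary 4.** (a) Splitting paths recursively into $t=\lfloor C\rfloor-2$ parts gives circuits of depth $O(\log k/\log C)$ and size $O(n^{t+1}\log k)\le n^C$.

For the lower bound, restrict the circuit to $\mathrm{PMM}_{\lfloor\sqrt n\rfloor,k}$ as in the proof of Theorem 1. If its depth $d$ is outside the range of Theorem 3, then $d=\Omega(\log n/\log\log n)=\Omega(\log k)$. Otherwise Theorem 3 gives $k^{1/(2d)}=O(C)$, so $d=\Omega(\log k/\log C)$.

(b) Apply Theorem 1 and recursive doubling with $k=2^{\lfloor d/2\rfloor}$. ∎

Finally, we justify the claim about the depth range of Theorem 1. The argument is a standard depth reduction; [COST] notes the analogous barrier for circuits.

**Proposition 11.** Suppose that $\mathsf{NL}\subseteq\mathsf{NC}^1$ non-uniformly. Then for $16\le k\le n$, $\mathrm{STCONN}(k)$ has formulas of depth $O(\log n/\log\log k)$ and size $n^{O(\sqrt{\log k})}$.

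*Proof.* Under the hypothesis, $\mathrm{STCONN}(k)$ has a fan-in-two formula of depth $O(\log n)$. Cut it into bands of height $h=\lfloor\frac12\log\log k\rfloor$. Each subtree within a band has at most $2^h\le\sqrt{\log k}$ inputs, so it can be replaced by a DNF with $2^{O(\sqrt{\log k})}$ literals. There are $O(\log n/h)$ bands. Composing these DNFs and pushing negations to the leaves gives the stated depth and size. ∎

So for any $k(n)\to\infty$, an $n^{\Omega(\log k)}$ lower bound at depth $\omega(\log n/\log\log k)$ would prove $\mathsf{NL}\not\subseteq\mathsf{NC}^1$.
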